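\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{thml}{Theorem}
\renewcommand{\thethml}{\Alph{thml}}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\eps}{\varepsilon}
\newcommand{\wt}[1]{\widetilde{#1}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\nc}{[\sigma]_A^{\mathrm{nc}}}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\sech}{sech}

\begin{document}

\title[Conformal classes without conjugate points]{Sharp bounds for metrics without conjugate points in a fixed conformal class}
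\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $(M,\sigma)$ be a closed hyperbolic surface. We show that the conformal factor of a metric $e^{2u}\sigma$ of area $A$ is uniformly bounded above as soon as this metric has no conjugate points. Such a bound was previously known in nonpositive curvature. Ours has the optimal constant when the injectivity radius of $\sigma$ is large and the optimal order when it is small. It comes from a sharp Schwarz lemma whose only extremal is the round hemisphere. We deduce bounds on the Laplace spectrum, the systole and the topological entropy, with no assumption on the curvature. The method also proves the conjectured inequality $\area B(p,R)\geqslant 8R^2/\pi$ for balls of radius at most half the injectivity radius in a surface.
\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a closed orientable surface of genus $\geqslant2$ and let $\sigma$ be a metric of curvature $-1$ on $M$. Fixing the conformal class of $\sigma$ and the total area leaves a great deal of freedom: the diameter can be arbitrarily large, and the systole and the first eigenvalue of the Laplacian can be arbitrarily small \cite[Section 4]{BE20}. Barthelm\'e and Erchenko discovered that this freedom disappears in nonpositive curvature. Their basic estimate \cite[Theorem A and its proof]{BE20} is that a nonpositively curved metric $g=e^{2u}\sigma$ of area $A$ satisfies
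\begin{equation}\label{eq_BE}
\max_M e^{2u}\leqslant \frac{A}{4\pi\tanh^2(\inj(\sigma)/2)}.
\end{equation}
In \cite{BE21}, they went on to bound the systole from below and the topological entropy from above. They extended these last two bounds to metrics which have no focal points and for which the integral of the positive part of the curvature is at most $2\pi-\eps$ \cite[Section 3]{BE21}.

From the point of view of the geodesic flow, the natural class is the larger one of metrics without conjugate points. For this class, \cite{BE20} contains a bound on the diameter, but the other estimates seem to have remained unknown. The proof of \eqref{eq_BE} rests on the differential inequality $\Delta_\sigma u\geqslant-1$, which is no longer available: a metric without conjugate points may contain large spherical caps \cite{Gu75}.

In this article, we obtain all these estimates assuming only the absence of conjugate points. Let $\nc$ be the family of smooth metrics without conjugate points that are conformal to $\sigma$ and have area $A$. Our main result is the following.

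\begin{thml}[Theorems \ref{thm_upper} and \ref{thm_example}]\label{thmA}
Let $x\in M$ and let $\iota$ be the injectivity radius of $\sigma$ at $x$. Every $g=e^{2u}\sigma\in\nc$ satisfies
\[
e^{2u(x)}\leqslant A\,\min\left\{\frac{1}{2\pi\tanh^2(\iota/2)},\ 1+\frac3\iota\right\}.
\]
Conversely, for every $\sigma$ and $x$, there is a metric $e^{2u}\sigma\in\nc$ with
\[
e^{2u(x)}\geqslant \frac{A}{2\pi}\max\left\{1,\frac1\iota\right\}.
\]
\end{thml}

The two bounds always agree up to a factor $8\pi$, and their ratio tends to $1$ as $\iota\to\infty$. Since there are closed hyperbolic surfaces with arbitrarily large injectivity radius, \eqref{eq_BE} becomes false in $\nc$, and replacing $4\pi$ by $2\pi$ is the optimal correction. For small $\iota$, the order $\iota^{-1}$ improves on \eqref{eq_BE} even in nonpositive curvature. We do not determine the exact supremum of $e^{2u(x)}$ for an individual pair $(\sigma,x)$. As in \cite{BE20}, bounds on the Laplace spectrum follow at once (Corollary \ref{cor_spectrum}).

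Theorem \ref{thmA} comes from a local statement. Call a Riemannian surface $\Sigma$ without boundary, not necessarily complete, \emph{simple} if for every $y\in\Sigma$ the map $\exp_y$ is a diffeomorphism from its domain of definition onto $\Sigma$. The universal cover of a complete surface without conjugate points is simple, and so is an open round hemisphere.

\begin{thml}[Theorem \ref{thm_schwarz}]\label{thmB}
Let $(\Sigma,g)$ be a simple surface and $F\colon\D\to\Sigma$ a conformal embedding of the unit disc. Write $F^*g=\lambda^2|dz|^2$. Then
\[
\lambda(0)^2\leqslant\frac2\pi\area_g F(\D).
\]
Equality holds if and only if $\lambda$ is a constant multiple of $(1+|z|^2)^{-1}$, that is, $F(\D)$ is a round hemisphere with pole $F(0)$.
\end{thml}

In nonpositive curvature, the same inequality holds with $1/\pi$ in place of $2/\pi$, simply because $\lambda^2$ is subharmonic.

Next, we bound distances from below. This removes both of the additional hypotheses of \cite{BE21} from the bounds on the systole and the entropy.

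\begin{thml}[Theorem \ref{thm_distance} and Corollary \ref{cor_systole}]\label{thmC}
Let $q>1+|\chi(M)|$. There is a constant $C=C(\sigma,q)$ such that, for every $g\in\nc$, the distance functions on the universal cover satisfy
\[
C^{-1}\min\{d_{\wt\sigma},d_{\wt\sigma}^{\,q}\}\leqslant A^{-1/2}d_{\wt g}\leqslant C\,d_{\wt\sigma}.
\]
In particular, $A^{-1/2}\sys(g)$ is bounded away from zero and $A^{1/2}h_{top}(g)$ is bounded above, by constants depending only on $\sigma$.
\end{thml}

Finally, one step in the proof of Theorem \ref{thmB} settles the two-dimensional case of a conjecture on the volume of small balls, which goes back to work of Berger and Croke (see \cite{Cr09,CCLW,CS} for its history).

\begin{thml}[Theorem \ref{thm_balls}]\label{thmD}
Let $\Sigma$ be a complete Riemannian surface and let $0<R\leqslant\inj(\Sigma)/2$. Then every ball of radius $R$ has area at least $8R^2/\pi$, with equality only for a round hemisphere.
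\end{thml}

Croke obtained this inequality on average over the center \cite{Cr84}, and for every ball with the constant $(8-\pi)/2$ \cite{Cr09}. Chambers, Croke, Liokumovich and Wen \cite{CCLW} obtained the sharp constant when $R$ is less than half the convexity radius.

We use the following notation. The area measure and the curvature of $g$ are $dA_g$ and $K_g$, and $\Delta=\operatorname{div}\operatorname{grad}$. Lifts to the universal cover carry a tilde. Given a background metric on an oriented surface and a unit vector $v$, we let $n$ be the rotation of $v$ by $\pi/2$, and we write $f_v,f_n,f_{vv},f_{nn}$ for the first and second covariant derivatives of a function $f$ in these directions. On the unit tangent bundle, $X$ generates the geodesic flow, $V$ generates the rotation of the fibers, and $\mu$ is the Liouville measure, for which the fibers have length $2\pi$. Thus $Xf_v=f_{vv}$, $Vf_v=f_n$ and $Vf_n=-f_v$. We write $t_+=\max\{t,0\}$.

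\section{Restrictions for metrics without conjugate points on a disc}\label{sec_disc}

In this section we prove Theorems \ref{thmB} and \ref{thmD}. We begin with the idea of the proof.

Write a metric on the disc as $Wg_0$, where $g_0$ is the metric of the unit hemisphere. The two endpoints of every geodesic of $g_0$ are conjugate. To first order in $W-1$, the absence of conjugate points therefore amounts to one linear inequality $\cC W(\gamma)\geqslant0$ for each half great circle $\gamma$. A suitable average of these inequalities is exactly Theorem \ref{thmB}. We will show that certain averages of the linearized inequalities remain true when $W$ is far from $1$. Averages with a slowly varying weight are obtained from the second variation formula. The weight that we need has a logarithmic singularity along the half circles through the pole, and its singular part is treated by a second argument, which follows the $Wg_0$-geodesics issued from a point.

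\subsection{An integral transform on the hemisphere}

Let $H=\{x\in\R^3: |x|=1,\ x_3\geqslant0\}$, with its round metric $g_0$, area measure $dA_0$ and pole $o$. Let $\zeta=x_3$ be the height function. On the unit tangent bundle $SH$, set $a=\zeta_v$ and $b=\zeta_n$. Then
\begin{equation}\label{eq_ab}
\zeta^2+a^2+b^2=1,\qquad X\zeta=a,\quad Xa=-\zeta,\quad Xb=0,\quad Va=b,\quad Vb=-a.
\end{equation}

Let $\cG$ be the space of oriented half great circles $\gamma\colon[0,\pi]\to H$ not contained in $\partial H$. Such a curve is determined by its initial point $\varphi\in\partial H$ and by $b=\cos\vartheta\in(-1,1)$, where $\vartheta$ is its initial angle with $\partial H$. Along it, $\zeta=\sin\vartheta\sin s$ and $a=\sin\vartheta\cos s$. Santal\'o's formula reads $d\mu=ds\,d\gamma$, where $d\gamma=d\varphi\,db$.

For $f\in C^\infty(H)$, define
\[
If(\gamma)=\int_\gamma f\,ds,\qquad
\cC f(\gamma)=\int_\gamma\left(\zeta^2f_{nn}-\zeta\langle\nabla\zeta,\nabla f\rangle\right)ds .
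\]
Differentiating with $\varphi$ fixed gives
\[
\partial_\vartheta If=\int_\gamma\sin s\,f_n\,ds,\qquad
\partial_\vartheta^2If=\int_\gamma(\sin^2s\,f_{nn}-\sin s\cos s\,f_v)\,ds.
\]
Since $\langle\nabla\zeta,\nabla f\rangle=af_v+bf_n$, it follows that
\begin{equation}\label{eq_C}
\cC f=\sin^2\vartheta\,(\partial_\vartheta^2-\cot\vartheta\,\partial_\vartheta)If=(1-b^2)^2\,\partial_b^2If.
\end{equation}

The weight that we need is
\begin{equation}\label{eq_N}
N(b)=\frac{b^2-1-\log b^2}{(1-b^2)^2}=P(1-b^2),\qquad\text{where}\quad P(x)=\sum_{k\geqslant0}\frac{x^k}{k+2}.
\end{equation}
It is positive, integrable, and decreasing in $|b|$. The next lemma is a form of Funk's inversion formula \cite{Fu13}.

\begin{lem}\label{lem_inversion}
For every $f\in C^\infty(H)$,
\[
\int_{\cG}N(b)\,\cC f\,d\gamma=4\pi\left(\int_Hf\,dA_0-2\pi f(o)\right).
\]
\end{lem}

\begin{proof}
Both sides are continuous in the $C^2$ norm and invariant under rotations about $o$. Polynomials are dense, and the rotational average of a polynomial is a polynomial in $\zeta$. So it is enough to consider $f=\zeta^k$.

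Let $c_k=\int_0^\pi\sin^ks\,ds$, so that $c_kc_{k+1}=2\pi/(k+1)$. Then $If=c_k(1-b^2)^{k/2}$. By \eqref{eq_C} and an integration by parts, the left-hand side equals
\[
8\pi\int_0^1\frac{1-b^2}{b}\,\partial_bIf\,db=-8\pi kc_k\int_0^1(1-b^2)^{k/2}db=-4\pi kc_kc_{k+1}=-\frac{8\pi^2k}{k+1}.
\]
Since $\int_H\zeta^kdA_0=2\pi/(k+1)$, the right-hand side has the same value.
\end{proof}

\subsection{Inequalities from the second variation}

The following lemma is a localized version of E.~Hopf's averaging argument \cite{Ho48}; see \cite{BaEm} for other localizations of that argument.

\begin{lem}\label{lem_hopf}
Let $g=e^{2u}h$ be a metric on an oriented surface without boundary, and suppose that no $g$-geodesic segment contains a pair of conjugate points. Then, for every compactly supported Lipschitz function $\psi$ on the unit tangent bundle of $h$,
\begin{equation}\label{eq_hopf}
\int\left((X\psi+u_nV\psi)^2-(K_h-\Delta u)\psi^2\right)d\mu\geqslant0,
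\end{equation}
where all the operators and the measure refer to $h$.
\end{lem}

\begin{proof}
Identify the unit tangent bundles of $g$ and $h$ by rescaling. Then
\begin{equation}\label{eq_conformal}
X_g=e^{-u}(X+u_nV),\qquad d\mu_g=e^{2u}d\mu,\qquad K_g=e^{-2u}(K_h-\Delta u).
\end{equation}
So the left-hand side of \eqref{eq_hopf} is $E=\int((X_g\psi)^2-K_g\psi^2)\,d\mu_g$.

Embed a neighborhood of the projection of the support of $\psi$ isometrically in a closed surface, with geodesic flow $\phi_t$, and extend $\psi$ by zero. For a unit vector $v$, put $f(t)=\psi(\phi_tv)\sin(\pi t/T)$ on $[0,T]$. The closure of each component of $\{f\neq0\}$ parametrizes a segment without conjugate points, so $\int_0^T(f'^2-K_gf^2)\,dt\geqslant0$. Integrating over $v$ and using the invariance of $\mu_g$, we get
\[
\frac T2E+\frac{\pi^2}{2T}\int\psi^2d\mu_g\geqslant0.
\]
Now let $T\to\infty$.
\end{proof}

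\begin{prop}\label{prop_smooth_weight}
Let $w$ be a smooth positive function on $H$ and let $W=w^2$. Suppose that no $Wg_0$-geodesic segment in the interior of $H$ contains a pair of conjugate points. Then, for every positive Lipschitz function $\nu$ on $[-1,1]$,
\[
\int_\cG\nu(b)^2\,\cC W\,d\gamma\geqslant2\int_{SH}\zeta^2w_n^2\left(3\nu(b)^2-(1-b^2)\nu'(b)^2\right)d\mu.
\]
\end{prop}

\begin{proof}
Let $\psi_0=\zeta\nu(b)$, $\psi=w\psi_0$ and $u=\log w$. Inequality \eqref{eq_hopf} holds for $(\psi-\eps)_+$ with $\eps>0$, hence for $\psi$. We have
\[
X\psi+u_nV\psi=wX\psi_0+w_v\psi_0+w_nV\psi_0,\qquad W\Delta u=\tfrac12\Delta W-2|\nabla w|^2.
\]
So the integrand in \eqref{eq_hopf} is $T_1+T_2+T_3$, where
\begin{align*}
T_1&=W\left((X\psi_0)^2-\psi_0^2\right)+W_v\psi_0X\psi_0,\\
T_2&=W_nX\psi_0V\psi_0+\tfrac12\psi_0^2\Delta W,\\
T_3&=(w_v\psi_0+w_nV\psi_0)^2-2|\nabla w|^2\psi_0^2.
\end{align*}

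By \eqref{eq_ab}, $X^2\psi_0=-\psi_0$. Thus $T_1=X(W\psi_0X\psi_0)$, whose integral over each $\gamma\in\cG$ is zero.

Next, $2T_2=\zeta aW_nV(\nu^2)+\zeta^2\nu^2(W_{vv}+W_{nn})$. We integrate the first term by parts along the fibers, and the term containing $W_{vv}$ by parts along geodesics. This gives
\[
2\int T_2\,d\mu=\int\nu^2\left(-\zeta(bW_n-aW_v)-2\zeta aW_v+\zeta^2W_{nn}\right)d\mu=\int_\cG\nu^2\,\cC W\,d\gamma.
\]

Finally, the cross term of $T_3$ is $w_vw_nV(\psi_0^2)$, which has the same integral as $(w_v^2-w_n^2)\psi_0^2$. Hence
\[
\int T_3\,d\mu=\int w_n^2\left((V\psi_0)^2-3\psi_0^2\right)d\mu.
\]
The proposition follows, since $(V\psi_0)^2=\zeta^2a^2\nu'^2\leqslant\zeta^2(1-b^2)\nu'^2$.
\end{proof}

The proposition cannot be applied to $\nu=\sqrt N$, but it applies to a truncation.

\begin{cor}\label{cor_regular_part}
Let $N_0(b)=\min\{N(b),N(1/3)\}$. Under the hypotheses of Proposition \ref{prop_smooth_weight},
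\[
\int_\cG N_0(b)\,\cC W\,d\gamma\geqslant\frac{\pi}{81}\int_H\zeta^2|\nabla w|^2dA_0.
\]
\end{cor}

\begin{proof}
Take $\nu=\sqrt{N_0}$. For $|b|<1/3$ we have $\nu'=0$. For $|b|>1/3$, put $x=1-b^2<8/9$. Then
\[
(1-b^2)\frac{\nu'^2}{\nu^2}=\frac{x}{1-x}\,Q(x)^2,\qquad\text{where}\quad Q(x)=\frac{(1-x)P'(x)}{P(x)}.
\]
From \eqref{eq_N},
\[
(1-x)P'(x)=\sum_{k\geqslant0}\frac{2x^k}{(k+2)(k+3)}\leqslant\frac13+\frac12\left(P(x)-\frac12\right),
\]
so $Q\leqslant\frac12+\frac1{12P}$. If $x\leqslant3/4$, then $P\geqslant1/2$ gives $\frac{x}{1-x}Q^2\leqslant\frac43$. If $3/4\leqslant x\leqslant8/9$, then $P\geqslant\frac12+\frac x3\geqslant\frac34$ gives
\[
\frac{x}{1-x}Q^2\leqslant8\left(\frac{11}{18}\right)^2=3-\frac1{81}.
\]
As $\nu^2\geqslant1/2$, we have $3\nu^2-(1-b^2)\nu'^2\geqslant1/162$ almost everywhere. To conclude, note that the integral of $w_n^2$ over a fiber is $\pi|\nabla w|^2$.
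\end{proof}

\subsection{Inequalities from the geodesics through a point}

We will need an elementary inequality.

\begin{lem}\label{lem_pointwise}
Let $\eps,\eta\in\R$ satisfy $\eta+\eps^2\leqslant1/4$, and let $\kappa=(1-3\eta)/2$. Then, for all $w>0$ and $\omega\in\R$,
\[
2w^{1/2}(\cos\omega+\eps\sin\omega)_+^{3/2}\leqslant2-3\eta+\kappa(w^2-1)+3w(\eta\cos\omega+\eps\sin\omega).
\]
\end{lem}

\begin{proof}
Write $c=\cos\omega$, $s=\sin\omega$ and $\ell=c+\eps s$. The right-hand side is
\[
\Phi=1+\kappa+\kappa w^2+w\left((1-2\kappa)c+3\eps s\right),
\]
and the hypothesis says that $8\kappa\geqslant1+12\eps^2$. In particular $(1-2\kappa)^2+9\eps^2\leqslant4\kappa(1+\kappa)$, so
\[
\Phi\geqslant1+\kappa+\kappa w^2-2w\sqrt{\kappa(1+\kappa)}\geqslant0.
\]
This settles the case $\ell\leqslant0$. If $\ell>0$, then $2w^{1/2}\ell^{3/2}\leqslant w\ell+\ell^2$, and
\[
\Phi-w\ell-\ell^2=(\kappa-\eps^2)\left((w-c)^2+s^2\right)+\left(\eps(w-c)+s\right)^2\geqslant0.\qedhere
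\]
\end{proof}

For $y$ in the interior of $H$ and $v\in S_yH$, let $\gamma_v\in\cG$ be the half great circle tangent to $v$.

\begin{prop}\label{prop_pencil}
Suppose that $(H,Wg_0)$ is isometrically embedded in a simple surface $(\Sigma,g)$. Let $y\in H$ be at spherical distance $\rho$ from $o$, where $\sin\rho\leqslant1/3$. Then
\[
\int_{S_yH}\cC W(\gamma_v)\,dv\geqslant0.
\]
\end{prop}

\begin{proof}
Write $W=w^2$. After scaling $g$, we may assume that $w(y)=1$.

Let $(r,\theta)$ be spherical polar coordinates centered at $y$, with $o$ on the ray $\theta=0$, and let $(e_r,e_\theta)$ be the associated $g_0$-orthonormal frame. Put $\tau=\tan\rho$, so that $\tau^2\leqslant1/8$, and define
\[
\Xi=\cot r+\tau\cos\theta,\qquad Z=\tau\sin\theta\;\Xi.
\]
Since $\zeta=\cos\rho\sin r\;\Xi$, both functions vanish on $\partial H$. We also set
\[
\eps=\tau\sin r\sin\theta,\qquad\eta=\tau\sin r\cos r\cos\theta+\tau^2\sin^2r\cos2\theta.
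\]
Then
\begin{equation}\label{eq_derivatives}
\nabla\Xi=-\frac{e_r+\eps e_\theta}{\sin^2r},\qquad dZ=\frac{-\tau\sin\theta\,dr+\eta\,d\theta}{\sin^2r},
\end{equation}
and
\begin{equation}\label{eq_small}
\eta+\eps^2\leqslant\tau\sin r\,|\cos r|+\tau^2\sin^2r\leqslant\tfrac12\left(\tau^2+\tau\sqrt{1+\tau^2}\right)\leqslant\tfrac14.
\end{equation}

Let $(t,\alpha)$ be $g$-geodesic polar coordinates centered at $y$, where $\alpha$ and $\theta$ describe initial directions in the same way. As $\Sigma$ is simple, they are defined on all of $\Sigma\smallsetminus\{y\}$, and $g=dt^2+J^2d\alpha^2$ with $J>0$. Moreover, each geodesic from $y$ eventually leaves $H$ and does not return. On $H\smallsetminus\{y\}$, define the angle $\omega$ by
\begin{equation}\label{eq_omega}
\partial_t=w^{-1}(\cos\omega\,e_r+\sin\omega\,e_\theta),\qquad\text{so that}\qquad dt=w(\cos\omega\,dr+\sin\omega\sin r\,d\theta).
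\end{equation}

For small $\delta>0$, let $H_\delta=H\cap\{r\geqslant\delta\}$. Each geodesic ray from $y$ crosses the circle $\{r=\delta\}$ exactly once. Along this circle, $\theta=\alpha+O(\delta)$ and $\partial_\theta t=O(\delta^2)$. Here and below, the implied constants may depend on $g$ and $y$.

\smallskip
\emph{Step 1: using the absence of conjugate points.} We claim that
\begin{equation}\label{eq_step1}
\iint_{H_\delta}J^{-2}\,dt\,d\alpha\leqslant\frac{2\pi}\delta+O(\delta).
\end{equation}
The argument uses the reduction of order for the Jacobi equation, as in \cite{Gr54}. Consider a whole geodesic through $y$, parametrized by signed arclength $t$. Let $j$ and $k$ solve $f''+K_gf=0$, with $j(0)=k'(0)=0$ and $j'(0)=k(0)=1$. Then $J=|j|$, and $m=k/j$ satisfies $m'=-j^{-2}$ and $m(t)=1/t+O(t)$.

Choose $T_-<0<T_+$ such that the geodesic meets $H$ only during $[T_-,T_+]$. The solution $k-m(T_+)j$ equals $1$ at $0$ and vanishes at $T_+$. It has no other zero, so it is positive at $T_-$. As $j(T_-)<0$, this means that $m(T_-)<m(T_+)$.

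The distance $r$, given the sign of $t$, is a smooth function of $t$ with derivative $1$ at $0$. So the geodesic crosses $\{r=\delta\}$ at times $t_\pm=\pm\delta+c\delta^2+O(\delta^3)$, with the same constant $c$ for both signs. Therefore
\[
\int_{T_-}^{t_-}\frac{dt}{j^2}+\int_{t_+}^{T_+}\frac{dt}{j^2}\leqslant m(t_+)-m(t_-)=\frac2\delta+O(\delta).
\]
Integrating over $\alpha\in[0,\pi)$ proves \eqref{eq_step1}.

\smallskip
\emph{Step 2: removing $J$.} Extend $\Xi$ by zero outside $H$; the extension is locally Lipschitz away from $y$. Let $\Lambda=-\partial_t\Xi$. Integrating along each ray, we find
\[
\iint_{H_\delta}\Lambda\,dt\,d\alpha=\int_{\{r=\delta\}}(\cot\delta+\tau\cos\theta)\,d\alpha=\frac{2\pi}\delta+O(\delta).
\]
By the inequality of arithmetic and geometric means, $2J\Lambda_+^{3/2}\geqslant3\Lambda-J^{-2}$. We integrate this against $dt\,d\alpha$ and use \eqref{eq_step1}. On the left-hand side,
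\[
J\,dt\,d\alpha=dA_g=w^2\sin r\,dr\,d\theta,\qquad\Lambda=\frac{\cos\omega+\eps\sin\omega}{w\sin^2r},
\]
by \eqref{eq_derivatives} and \eqref{eq_omega}. We obtain
\begin{equation}\label{eq_step2}
\iint_{H_\delta}2w^{1/2}(\cos\omega+\eps\sin\omega)_+^{3/2}\,\frac{dr\,d\theta}{\sin^2r}\geqslant\frac{4\pi}\delta-O(\delta).
\end{equation}

\smallskip
\emph{Step 3: removing $\omega$.} By \eqref{eq_derivatives} and \eqref{eq_omega},
\[
dt\wedge dZ=w(\eta\cos\omega+\eps\sin\omega)\,\frac{dr\wedge d\theta}{\sin^2r}.
\]
The function $Z$ vanishes on $\partial H$ and is $O(1/\delta)$ on $\{r=\delta\}$, where $\partial_\theta t=O(\delta^2)$. By Stokes' theorem, $\int_{H_\delta}dt\wedge dZ=O(\delta)$. Similarly,
\[
\iint_{H_\delta}(2-3\eta)\frac{dr\,d\theta}{\sin^2r}=\iint_{H_\delta}(-2\partial_r\Xi-3\partial_\theta Z)\,dr\,d\theta=4\pi\cot\delta.
\]
Thanks to \eqref{eq_small}, we can bound the integrand of \eqref{eq_step2} by Lemma \ref{lem_pointwise}. The terms of order $1/\delta$ cancel, and we are left with
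\begin{equation}\label{eq_step3}
\iint_{H_\delta}(1-3\eta)(W-1)\,\frac{dr\,d\theta}{\sin^2r}\geqslant-O(\delta).
\end{equation}

\smallskip
\emph{Step 4: identifying the left-hand side.} Let $f=W-1$, so that $\cC W=\cC f$ and $f(y)=0$. Along the great circles through $y$ we have $n=\pm e_\theta$, and hence $f_{nn}=f_{\theta\theta}/\sin^2r+\cot r\,f_r$. Using $\zeta=\cos\rho\sin r\;\Xi$ and $\Xi\,\partial_\theta\Xi=-Z$, we compute
\begin{align*}
\frac{\zeta^2f_{nn}-\zeta\langle\nabla\zeta,\nabla f\rangle}{\cos^2\rho}&=\Xi^2f_{\theta\theta}+\Xi f_r+Zf_\theta\\
&=\partial_\theta\left(\Xi^2f_\theta+3Zf\right)+\partial_r(\Xi f)+\frac{(1-3\eta)f}{\sin^2r}.
\end{align*}
Integrate over $H_\delta$ against $dr\,d\theta$. There is no boundary term on $\partial H$. The boundary term on $\{r=\delta\}$ is $-\int\Xi f\,d\theta$, which is $O(\delta)$ because $f=O(\delta)$ and $\int f\,d\theta=O(\delta^2)$ on this circle. Each $\gamma_v$ consists of two radial segments, so
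\[
\int_{S_yH}\cC W(\gamma_v)\,dv=2\cos^2\rho\,\lim_{\delta\to0}\iint_{H_\delta}(1-3\eta)f\,\frac{dr\,d\theta}{\sin^2r}.
\]
This is nonnegative by \eqref{eq_step3}.
\end{proof}

Averaging over $y$ takes care of the singular part of $N$.

\begin{cor}\label{cor_singular_part}
If $(H,Wg_0)$ is isometrically embedded in a simple surface, then
\[
\int_\cG(N-N_0)(b)\,\cC W\,d\gamma\geqslant0.
\]
\end{cor}

\begin{proof}
Let $0<\beta\leqslant1/3$. Define an integrable function $p_\beta\geqslant0$ on $H$ by
\[
p_\beta=\frac{\zeta}{\pi\sqrt{\beta^2-(1-\zeta^2)}}\quad\text{where }1-\zeta^2<\beta^2,\qquad p_\beta=0\quad\text{elsewhere}.
\]
Along $\gamma\in\cG$, we have $1-\zeta^2=a^2+b^2$ and $da=-\zeta\,ds$. Hence $\int_\gamma p_\beta\,ds$ equals $1$ if $|b|<\beta$, and $0$ otherwise. Proposition \ref{prop_pencil} applies at every point where $p_\beta>0$, so Santal\'o's formula gives
\[
\int_{\{|b|<\beta\}}\cC W\,d\gamma=\int_Hp_\beta(y)\int_{S_yH}\cC W(\gamma_v)\,dv\,dA_0(y)\geqslant0.
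\]
Now multiply by $-N'(\beta)\geqslant0$ and integrate over $\beta\in(0,1/3)$.
\end{proof}

\subsection{The Schwarz lemma}

We identify $H$ with $\overline\D$ by stereographic projection, so that $o=0$ and $g_0=4(1+|z|^2)^{-2}|dz|^2$. The following statement contains Theorem \ref{thmB}, since $w=\frac12(1+|z|^2)\lambda$ and equality clearly holds when $w$ is constant.

\begin{thm}\label{thm_schwarz}
Let $(\Sigma,g)$ be a simple surface and $F\colon\D\to\Sigma$ a conformal embedding. Write $F^*g=w^2g_0$. Then
\[
\area_gF(\D)\geqslant2\pi w(0)^2+\frac1{324}\int_\D\zeta^2|\nabla w|^2dA_0.
\]
\end{thm}

\begin{proof}
Suppose first that $F$ extends to a smooth embedding of $\overline\D$. Adding Corollaries \ref{cor_regular_part} and \ref{cor_singular_part} and applying Lemma \ref{lem_inversion} to $W=w^2$, we get
\[
4\pi\left(\area_gF(\D)-2\pi w(0)^2\right)=\int_\cG N\,\cC W\,d\gamma\geqslant\frac\pi{81}\int_H\zeta^2|\nabla w|^2dA_0.
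\]
In general, apply this to $z\mapsto F(sz)$ for $s<1$, let $s\to1$, and use Fatou's lemma.
\end{proof}

\subsection{Lower bound on the area of small balls}

Here only Proposition \ref{prop_smooth_weight} is needed.

\begin{thm}\label{thm_balls}
Let $(\Sigma,g)$ be a complete surface, $p\in\Sigma$ and $0<R\leqslant\inj(\Sigma)/2$. Then $\area B(p,R)\geqslant8R^2/\pi$, and equality holds only if $B(p,R)$ is a round hemisphere.
\end{thm}

\begin{proof}
Every geodesic segment in the open ball has length less than $2R$. Otherwise it would contain a minimizing segment of length $2R$, whose endpoints are at distance less than $2R$. So these segments have no conjugate points.

The closed ball is a smooth disc. By uniformization, it is isometric to $(H,Wg_0)$ for some smooth positive $W=w^2$, with $p$ corresponding to $o$. Take $\nu(b)=(1+|b|)^{-1}$. Since $|\nu'|\leqslant\nu$, Proposition \ref{prop_smooth_weight} shows that $\int_\cG\nu^2\,\cC W\,d\gamma\geqslant0$, with strict inequality unless $w$ is constant. By \eqref{eq_C} and two integrations by parts,
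\[
\int_\cG\nu^2\,\cC W\,d\gamma=\int_\cG(1-|b|)^2\partial_b^2IW\,d\gamma=2\int_\cG IW\,d\gamma-4\int_0^{2\pi}IW(\varphi,0)\,d\varphi.
\]
There are no boundary terms at $b=\pm1$, because $\partial_bIW=O((1-b^2)^{-1/2})$.

The first term on the right is $4\pi\area B(p,R)$. A half circle with $b=0$ passes through $o$, so its $g$-length is at least $2R$, and $IW(\varphi,0)\geqslant4R^2/\pi$ by the Cauchy--Schwarz inequality. Hence $4\pi\area B(p,R)\geqslant32R^2$, and equality forces $w$ to be constant.
\end{proof}

\section{Restrictions for metrics with fixed area in a fixed conformal class}\label{sec_closed}

We return to the closed hyperbolic surface $(M,\sigma)$. Let $\Gamma$ be the group of deck transformations of $\wt M$. In this section and the next, $d$ denotes the distance of $\sigma$ or of $\wt\sigma$.

\subsection{Upper bound on the conformal factor}

\begin{thm}\label{thm_upper}
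Let $g=e^{2u}\sigma\in\nc$, let $x\in M$, and let $\iota$ be the injectivity radius of $\sigma$ at $x$. Then
\[
e^{2u(x)}\leqslant A\,\Theta(\iota),\qquad\text{where}\quad\Theta(\iota)=\min\left\{\frac1{2\pi\tanh^2(\iota/2)},\ 1+\frac3\iota\right\}.
\]
\end{thm}

\begin{proof}
Identify $(\wt M,\wt\sigma)$ with the Poincar\'e disc so that $0$ is a lift of $x$. The $\wt\sigma$-ball $B_R$ of radius $R$ about $0$ is the image of $F(z)=\tanh(R/2)\,z$, and for this map $\lambda(0)=2e^{u(x)}\tanh(R/2)$. The surface $(\wt M,\wt g)$ is simple, so Theorem \ref{thmB} gives
\begin{equation}\label{eq_ball}
e^{2u(x)}\leqslant\frac{\area_{\wt g}B_R}{2\pi\tanh^2(R/2)}.
\end{equation}
The first bound is the case $R=\iota$.

For the second bound, choose $R$ with $\sinh R=1$. Then $e^R=\coth(R/2)=1+\sqrt2$. We estimate the number $m$ of lifts in $B_R$ of a point of $M$. Suppose that $m\geqslant2$, and let $y$ be one of these lifts. The others are images of $y$ by elements $\gamma\in\Gamma$ with $\sinh(d(y,\gamma y)/2)<1$. Two nontrivial elements $\gamma_1,\gamma_2\in\Gamma$ with different axes satisfy
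\[
\sinh(d(y,\gamma_1y)/2)\,\sinh(d(y,\gamma_2y)/2)\geqslant1,
\]
see \cite[Theorem 8.3.1]{Be83}. So all the lifts lie in one orbit of a cyclic group $\langle\gamma\rangle$, and two of them differ by $\gamma^k$ with $k\geqslant m-1$.

Let $L$ be the axis of $\gamma$ and $l$ its translation length. Every point $z$ satisfies $\sinh(d(z,\gamma^kz)/2)=\cosh d(z,L)\sinh(kl/2)$. Therefore
\[
1>\cosh d(y,L)\sinh\frac{kl}2\geqslant(m-1)e^{-R}\cosh d(0,L)\sinh\frac l2\geqslant(m-1)e^{-R}\sinh\iota.
\]
Thus $m\leqslant1+3/\iota$, and $\area_{\wt g}B_R\leqslant(1+3/\iota)A$. As $(1+\sqrt2)^2<2\pi$, the second bound follows from \eqref{eq_ball}.
\end{proof}

The function $\Theta$ is decreasing, and the Dirichlet energy is conformally invariant. So the min-max principle extends the spectral estimates of \cite{BE20}, with explicit constants. We denote by $\wt\lambda_1$ the bottom of the $L^2$-spectrum of the universal cover, which is $1/4$ for $\sigma$.

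\begin{cor}\label{cor_spectrum}
Let $\Theta=\Theta(\inj(\sigma))$. For every $g\in\nc$ and every $k$,
\[
\lambda_k(g)\geqslant\frac{\lambda_k(\sigma)}{A\Theta},\qquad\wt\lambda_1(g)\geqslant\frac1{4A\Theta},\qquad\diam(M,g)\leqslant\sqrt{A\Theta}\,\diam(M,\sigma).
\]
\end{cor}

\subsection{Lower bounds on the length of curves}

\begin{thm}\label{thm_distance}
For every $q>1+|\chi(M)|$, there is a constant $C=C(\sigma,q)$ such that every $g\in\nc$ satisfies
\[
C^{-1}\min\{d,d^{\,q}\}\leqslant A^{-1/2}d_{\wt g}\leqslant Cd\qquad\text{on }\wt M\times\wt M.
\]
\end{thm}

\begin{proof}
The upper bound follows from Theorem \ref{thm_upper}. For the lower bound, we may assume that $A=1$. Write $g=e^{2u}\sigma$. Lemma \ref{lem_hopf}, applied to functions on $M$, gives
\begin{equation}\label{eq_hopf_M}
-\int_M\psi^2\Delta u\,dA_\sigma\leqslant\int_M\psi^2dA_\sigma+\frac12\int_M|\nabla\psi|^2dA_\sigma.
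\end{equation}
By density, this holds for all $\psi\in H^1(M)$.

Let $G$ be the Green function of $\sigma$, normalized to have mean zero. Then $G-\frac1{2\pi}\log\frac1d$ is bounded. For a probability measure $m$, write $Gm=\int G(\cdot,y)\,dm(y)$. In what follows, $C_0,C_1,\dots$ are positive constants depending only on $\sigma$ and $q$.

Let $m'=e^{2u}dA_\sigma$. This is a probability measure, and its density is bounded by Theorem \ref{thm_upper}. So $|Gm'|\leqslant C_0$. By Jensen's inequality,
\begin{equation}\label{eq_jensen}
\int u\,dm'\geqslant-\tfrac12\log\int e^{-2u}dm'=-\tfrac12\log(2\pi|\chi(M)|).
\end{equation}

Let $\delta_0=\min\{1,\inj(\sigma)/2\}$ and $0<\delta\leqslant\delta_0$. Let $c$ be a path in $M$ which starts at a point $p$ and reaches $\sigma$-distance $\delta$ from $p$. For $t\in[0,\delta]$, let $c_t$ be its first point at distance $t$ from $p$. Let $m$ be the image of $dt/\delta$ under $t\mapsto c_t$, and put $L=\frac1{2\pi}\log\frac1\delta$. Since $d(z,c_t)\geqslant|d(z,p)-t|$ for all $z$, we have $-C_1\leqslant Gm\leqslant L+C_1$.

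The function $U=Gm'-Gm$ has mean zero and satisfies $-\Delta U=m'-m$ and $-L-C_2\leqslant U\leqslant C_2$. As both potentials are bounded, $U\in H^1(M)$ and
\[
\int_M|\nabla U|^2dA_\sigma=\int U\,d(m'-m)\leqslant L+2C_2.
\]
Fix $B>0$ such that $|\chi(M)|+\frac1{16\pi B}\leqslant q-1$, and define $\psi>0$ by $\psi^2=U+L+C_2+B$. Then $|\nabla\psi|^2\leqslant|\nabla U|^2/(4B)$, and \eqref{eq_hopf_M} yields
\[
\int u\,dm'-\int u\,dm\leqslant2\pi|\chi(M)|(L+C_2+B)+\frac{L+2C_2}{8B}\leqslant(q-1)\log\frac1\delta+C_3.
\]
We combine this with \eqref{eq_jensen} and use Jensen's inequality again. The $g$-length of $c$ satisfies
\[
l_g(c)\geqslant\int_0^\delta e^{u(c_t)}dt\geqslant\delta\exp\left(\int u\,dm\right)\geqslant C_4^{-1}\delta^q.
\]

Now take a path in $\wt M$ whose endpoints are at $\wt\sigma$-distance $D>0$. If $D\leqslant\delta_0$, apply the last estimate to its projection with $\delta=D$. Otherwise, cut the path into $\lfloor D/\delta_0\rfloor$ pieces whose endpoints are at distance at least $\delta_0$, and apply the estimate to each piece with $\delta=\delta_0$.
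\end{proof}

\begin{cor}\label{cor_systole}
There is a constant $C=C(\sigma)$ such that every $g\in\nc$ satisfies
\[
\sys(g)\geqslant C^{-1}\sqrt A\qquad\text{and}\qquad h_{top}(g)\leqslant C/\sqrt A.
\]
Moreover, the distance functions of the metrics in $\nc$ form a precompact subset of $C^0(M\times M)$, and each limit is a distance inducing the topology of $M$.
\end{cor}

\begin{proof}
Fix $q=2+|\chi(M)|$. A noncontractible closed curve lifts to a path whose endpoints are at $\wt\sigma$-distance at least $\sys(\sigma)$, which gives the first bound. On a closed manifold without conjugate points, the topological entropy equals the volume entropy \cite{FM82}. The latter is the exponential growth rate of a $\Gamma$-orbit for $d_{\wt g}$. For $d$ this rate is $1$, so Theorem \ref{thm_distance} gives the second bound. The inequalities of that theorem descend to $M$, and the last assertion follows from the Arzel\`a--Ascoli theorem.
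\end{proof}

\section{Examples of metrics with large conformal factor}\label{sec_examples}

We now show that Theorem \ref{thm_upper} is optimal in the sense described in the introduction. On the hyperbolic plane, the metric $\sech^2d(p,\cdot)\,\wt\sigma$ is a unit hemisphere with pole $p$. Our examples are obtained by summing its translates under $\Gamma$. For an earlier construction of closed surfaces with spherical caps and no conjugate points, see \cite{Gu75}.

\begin{lem}\label{lem_criterion}
Let $W$ be a smooth positive function on $M$. Suppose that, for every $\sigma$-unit vector $n$,
\begin{equation}\label{eq_criterion}
\frac34\,\frac{W_n^2}{W}\leqslant W+\frac12W_{nn}.
\end{equation}
Then $g=W\sigma$ has no conjugate points.
\end{lem}

\begin{proof}
Write $W=e^{2u}$. Then \eqref{eq_criterion} reads $u_n^2-u_{nn}\leqslant1$. By \eqref{eq_conformal}, $X_ge^u=u_v$, and therefore
\[
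X_g^2e^u+K_ge^u=e^{-u}(u_{vv}+u_n^2-1-\Delta u)=e^{-u}(u_n^2-u_{nn}-1)\leqslant0.
\]
So, along each $g$-geodesic, the positive function $f=e^u$ satisfies $f''+K_gf\leqslant0$. By Sturm's comparison theorem, no nonzero solution of the Jacobi equation vanishes twice.
\end{proof}

\begin{thm}\label{thm_example}
Let $x\in M$ and let $\iota$ be the injectivity radius of $\sigma$ at $x$. There is a metric $e^{2u}\sigma\in\nc$ such that $e^{2u(x)}\geqslant\frac A{2\pi}\max\{1,1/\iota\}$.
\end{thm}

\begin{proof}
By scaling, we may assume that $A=2\pi$. Let $p$ be a lift of $x$, and define
\[
W=\sum_{\gamma\in\Gamma}\sech^2d(\gamma p,\cdot).
\]
The number of orbit points in a ball of radius $r$ is $O(e^r)$, so the series converges locally uniformly with all its derivatives. It defines a smooth positive function on $M$, and the area of $W\sigma$ is $2\pi\int_0^\infty\sech^2r\sinh r\,dr=2\pi$.

The Hessian of $\phi=\cosh d(\gamma p,\cdot)$ is $\phi\,\wt\sigma$. So for the summand $\phi^{-2}$, both sides of \eqref{eq_criterion} are equal to $3\phi_n^2/\phi^4$. The right-hand side of \eqref{eq_criterion} is linear in $W$, and the left-hand side is subadditive by the Cauchy--Schwarz inequality. Hence $W$ satisfies \eqref{eq_criterion}, and $W\sigma\in\nc$.

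Finally, choose $\gamma\in\Gamma$ with $d(p,\gamma p)=2\iota$. Then $d(p,\gamma^kp)\leqslant2|k|\iota$, so
\[
W(x)\geqslant\sum_{k\in\mathbb Z}\sech^2(2k\iota).
\]
The term $k=0$ equals $1$. Since $\sech^2$ has a positive Fourier transform, the Poisson summation formula shows that the sum is also at least $\frac1{2\iota}\int_\R\sech^2=\frac1\iota$.
\end{proof}

\begin{rem}
The order $1/\iota$ is already attained in nonpositive curvature. Indeed, take $W=\sum_\gamma\sech^4(d(\gamma p,\cdot)/2)$. Then $W\wt\sigma$ is a sum of conformal flat metrics, and sums of log-subharmonic functions are log-subharmonic, so $W\sigma$ is nonpositively curved. Its area is $4\pi$, and the argument above gives $W(x)\geqslant\max\{1,4/(3\iota)\}$.
\end{rem}

\begin{thebibliography}{CCLW17}

\bibitem[BaE13]{BaEm} V.~Bangert and P.~Emmerich, \emph{Area growth and rigidity of surfaces without conjugate points}, J. Differential Geom. \textbf{94} (2013); arXiv:1201.2883.

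\bibitem[BE20]{BE20} T.~Barthelm\'e and A.~Erchenko, \emph{Flexibility of geometrical and dynamical data in fixed conformal classes}, Indiana Univ. Math. J. \textbf{69} (2020); arXiv:1709.09234.

\bibitem[BE21]{BE21} T.~Barthelm\'e and A.~Erchenko, \emph{Geometry and entropies in a fixed conformal class on surfaces}, Ann. Inst. Fourier \textbf{71} (2021); arXiv:1902.02896.

\bibitem[Be83]{Be83} A.~F.~Beardon, \emph{The geometry of discrete groups}, Graduate Texts in Mathematics 91, Springer, 1983.

\bibitem[CCLW17]{CCLW} G.~R.~Chambers, C.~Croke, Y.~Liokumovich and H.~Wen, \emph{Area of convex disks}, arXiv:1701.06594.

\bibitem[CS20]{CS} M.~Cossarini and S.~Sabourau, \emph{Minimal area of Finsler disks with minimizing geodesics}, arXiv:2010.00701.

\bibitem[Cr84]{Cr84} C.~Croke, \emph{Curvature free volume estimates}, Invent. Math. \textbf{76} (1984), 515--521.

\bibitem[Cr09]{Cr09} C.~Croke, \emph{Area of small disks}, Bull. Lond. Math. Soc. \textbf{41} (2009), 701--708.

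\bibitem[FM82]{FM82} A.~Freire and R.~Ma\~n\'e, \emph{On the entropy of the geodesic flow in manifolds without conjugate points}, Invent. Math. \textbf{69} (1982), 375--392.

\bibitem[Fu13]{Fu13} P.~Funk, \emph{\"Uber Fl\"achen mit lauter geschlossenen geod\"atischen Linien}, Math. Ann. \textbf{74} (1913), 278--300.

\bibitem[Gr54]{Gr54} L.~W.~Green, \emph{Surfaces without conjugate points}, Trans. Amer. Math. Soc. \textbf{76} (1954), 529--546.

\bibitem[Gu75]{Gu75} R.~Gulliver, \emph{On the variety of manifolds without conjugate points}, Trans. Amer. Math. Soc. \textbf{210} (1975), 185--201.

\bibitem[Ho48]{Ho48} E.~Hopf, \emph{Closed surfaces without conjugate points}, Proc. Nat. Acad. Sci. U.S.A. \textbf{34} (1948), 47--51.

\end{thebibliography}

\end{document}
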